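\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\nnorm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\par\nopagebreak\smallskip}

\begin{document}

\title[Relativistic fluids near the Mixmaster singularity]{Stability and breakdown of relativistic fluids near the Mixmaster singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

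\begin{abstract}
We study the relativistic Euler equations with $P=K\rho$, $0<K<1$, without symmetry, near the oscillatory big bang of almost every vacuum Bianchi IX spacetime. Among the solutions with the asymptotics predicted by Belinskii, Khalatnikov and Lifshitz, we determine exactly which are stable. If the asymptotic momentum is nowhere orthogonal to a Kasner axis, then all nearby solutions pass through infinitely many bounces and tilt transitions and reach the singularity, and all asymptotic data of this kind occur. In every other case, which includes the fluid at rest and all irrotational flows, open sets of arbitrarily small smooth perturbations break down before the singularity. The existence statements come from a global theory for symmetric hyperbolic systems whose singular coefficients oscillate.
\end{abstract}

\maketitle

\section{Introduction}

Beyer, Oliynyk and Olvera-Santamar\'ia \cite{BOO} showed that a variety of global existence problems can be reduced to Fuchsian systems
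\begin{equation}\label{fuchs}
B^0(t,u)\partial_t u+B^i(t,u)\nabla_i u=\frac1t\mathcal{B}(t,u)\mathbb{P}u+F(t,u),
\end{equation}
whose small solutions reach the singular time $t=0$ because $\mathcal{B}\mathbb{P}$ has a sign. One of their applications concerns perfect fluids near a big bang. There they ask whether the solutions with the expected asymptotics, constructed in \cite{BL}, form an open set, and they prove a stability theorem for Gowdy symmetric fluids on Kasner spacetimes when the sound speed is large enough. Beyer and Oliynyk removed the symmetry \cite{BO1} and, near FLRW spacetimes with a scalar field, included the coupling to gravity \cite{BO2}. Beyer \cite{Be} has treated a range of smaller sound speeds, for which the fluid approaches the speed of light.

In all of these works the geometry settles down to a Kasner state. According to Belinskii, Khalatnikov and Lifshitz (BKL) \cite{BKL}, a generic big bang without stiff matter does not. It oscillates forever, and its prototype is the vacuum Bianchi IX, or \emph{Mixmaster}, spacetime. Rigorous results on this spacetime include \cite{Ri1,Br,BD}. See also \cite{Ri2} for linear waves on anisotropic big bang backgrounds, and the recent preprint \cite{Pr} on inhomogeneous oscillatory solutions of Einstein's equations. A fluid near such a singularity is expected to undergo infinitely many \emph{tilt transitions} \cite{HBW,UEWE}, and its velocity is expected to steepen where it changes sign \cite{LC}. Marshall \cite{Ma} observed repeated tilt transitions numerically and pointed out the absence of rigorous results on oscillatory fluid models. We know of no earlier theorem that takes an inhomogeneous non-stiff fluid through infinitely many bounces.

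The aim of this article is to settle the question of \cite{BOO} for a fluid on a Mixmaster spacetime, for all sound speeds $0<\sqrt K<1$ and with no symmetry assumption on the fluid. The BKL prediction \cite{LK,BKL} is that the particle number per coordinate volume, $e^\nu$, and the components $w_1,w_2,w_3$ of the momentum per particle along the Kasner axes converge at the singularity. For almost every Mixmaster spacetime we show that a solution with this behaviour is nonlinearly stable if and only if
\begin{equation}\label{nondeg}
w_1^\infty w_2^\infty w_3^\infty\neq0\quad\text{everywhere.}
\end{equation}
Every smooth limit $(\nu^\infty,w^\infty)$ that satisfies \eqref{nondeg}, however large, belongs to exactly one solution, and these solutions form an open set. If \eqref{nondeg} fails at even one point, then open sets of arbitrarily small perturbations break down while the spacetime is still smooth. So the fluid at rest, which is stable on a Kasner spacetime for large sound speeds, is unstable here for every $K\in(0,1)$. The precise statement is Theorem \ref{main}.

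Two features keep this problem out of the form \eqref{fuchs}. The eigenvalues of the singular term change sign infinitely often. Moreover, the spacetime keeps returning to the flat Kasner states, so the coefficients of the spatial derivatives do not decay like any power of the volume. Under \eqref{nondeg} the two difficulties offset each other: whenever a spatial derivative decays slowly, the fluid moves in that direction at almost the speed of light, and the derivative acts as a pure transport. In Section \ref{abs} we prove a global existence theorem for systems with this structure, in which no sign condition appears. It uses the device of Rodnianski and Speck \cite{RS}, see also \cite{FRS}, of interpolating between low order transport estimates and high order energies whose growth rate is independent of the order.

The proof of breakdown does not follow a shock. We first show, by a Riccati argument in the manner of Lax \cite{Lax}, that convergence alone forces a scale invariant gradient bound. We then let a nearly flat Kasner epoch amplify a tiny perturbation into two supersonic streams. Here we use the damping of high derivatives in rescaled coordinates that is familiar from self-similar blow-up \cite{MRRS}. The domains of dependence of the two streams overlap, and this contradicts uniqueness. Arguments for breakdown based on the finite speed of sound go back to Sideris \cite{Si}. The properties of typical Mixmaster spacetimes that we need are proved in Appendix \ref{app}, by a phase space volume argument whose idea is due to Brehm \cite{Br}.

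\section{Preliminaries}

\subsection{Frames and norms}
Let $\Sigma=SU(2)\cong\mathbb{S}^3$. We fix left invariant vector fields $e_1,e_2,e_3$ with $[e_i,e_j]=\sum_k\epsilon_{ijk}e_k$, the dual forms $\omega^i$, and a right invariant frame $Z_1,Z_2,Z_3$. These vector fields are divergence free, each $Z_i$ commutes with each $e_j$, and the orbits of $e_i$ are circles. We write $Z^\alpha$ for a product of $|\alpha|$ of the $Z_i$ and define the norms of $C^r$ and $H^k$ by means of these operators. Spaces of smooth functions carry the $C^\infty$ topology.

\subsection{Constants}
The letters $C$ and $c$ stand for positive constants, $x\lesssim y$ means $x\le Cy$, and $x\approx y$ means $x\lesssim y\lesssim x$. Constants never depend on time.

\subsection{Local theory}
We use the Sobolev, Moser and interpolation inequalities and the following facts about quasilinear symmetrizable hyperbolic systems \cite{Maj,Ta}. Smooth data generate a unique local smooth solution in both time directions. It continues, and keeps its regularity, as long as its $C^1$ norm is bounded. On compact time intervals it depends continuously on the data and the coefficients (Cauchy stability). Finally, two $C^1$ solutions with the same data on the base of a truncated cone agree in the cone if its lateral boundary is an outflow boundary for all characteristics of \emph{one} of them.

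\section{Oscillatory symmetric hyperbolic systems}\label{abs}

In this section the singularity is at $\tau=\infty$, the index $j$ is summed, and we consider
\begin{equation}\label{sys}
\partial_\tau W+c^j(\tau)e_jW=A^j(\tau,W)e_jW+F(\tau,W)
\end{equation}
for $W:[T,\infty)\times\Sigma\to\Rbb^m$, $T\ge0$, with smooth coefficients.

\subsection{Coefficient assumptions}\label{coeff}
We assume that there are constants $\sigma,\Lambda>0$, a bounded integrable function $f(\tau)\ge0$ and a smooth family of inner products $S(\tau,W)$ on $\Rbb^m$ for which the following hold, uniformly for $W$ in bounded sets. Here $|\xi|$ is the Euclidean norm and $|\xi|_\tau^2=S(\tau,0)(\xi,\xi)$.
\begin{enumerate}[(i)]
\item $|c^j|+|\partial_W^rF|\lesssim f$ and $|\partial_W^rA^j|\lesssim e^{-\sigma\tau}$ for all $r\geq0$.
\item The $A^j$ are symmetric with respect to $S$, and
\[
e^{-\Lambda\tau}|\xi|\lesssim|\xi|_\tau\lesssim e^{\Lambda\tau}|\xi|,\quad
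S(\xi,\xi)\approx|\xi|_\tau^2,\quad
|\partial_\tau S(\xi,\xi)|+|\partial_WS(\xi,\xi)|\lesssim|\xi|_\tau^2 .
\]
\item If $r\ge1$ and $\mathcal{M}(\xi_1,\dots,\xi_r)$ is $\partial_W^{r-1}A^j(\xi_1,\dots,\xi_{r-1})\xi_r$ or $\partial_W^rF(\xi_1,\dots,\xi_r)$, then
\[
|\mathcal{M}(\xi_1,\dots,\xi_r)|_\tau\lesssim|\xi_l|_\tau\prod_{l'\ne l}|\xi_{l'}|\qquad\text{for every }l.
\]
In addition, $|\partial_WA^j(\eta)\xi|_\tau\lesssim f|\eta||\xi|_\tau$.
\end{enumerate}
The symmetrizer may degenerate exponentially, and in different directions at different times.

\subsection{Preliminary estimates}
Given a solution $W$, put $\nnorm{\xi}_k^2=\sum_{|\alpha|\le k}\int_\Sigma S(\tau,W)(Z^\alpha\xi,Z^\alpha\xi)$. If $\norm{W}_{C^1}\le R$, then $\partial_\tau W$ is bounded. By (ii), (iii) and an integration by parts, every solution of
\begin{equation}\label{lin}
\partial_\tau\xi+c^je_j\xi=A^j(\tau,W)e_j\xi+G
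\end{equation}
then satisfies
\begin{equation}\label{L2}
\bigl|\partial_\tau\nnorm{\xi}_0\bigr|\le C(R)\nnorm{\xi}_0+\nnorm{G}_0 .
\end{equation}

\begin{lem}\label{growth}
For each $R$ there is a constant $a$, independent of $k\geq 3$, such that every smooth solution of \eqref{sys} on $[T,T']$ with $\norm{W}_{C^2}\le R$ satisfies
\[
\norm{W(\tau)}_{H^k}\le C(k,R)\,e^{a\tau}\bigl(1+\norm{W(T)}_{H^k}\bigr).
\]
\end{lem}

\begin{proof}
For $1\le|\alpha|\le k$, the function $Z^\alpha W$ solves \eqref{lin}, where $G$ is a sum of terms $\mathcal{M}(\xi_1,\dots,\xi_r)$. Each $\xi_l$ is a derivative of $W$ of order $k_l$, with $1\le k_l\le k$ and $\sum k_l\le k+1$. A factor of order $k$ occurs only in
\[
\partial_WF(Z^\alpha W),\qquad \partial_WA^j(Z^\alpha W)e_jW,\qquad \partial_WA^j(Z_iW)e_jZ^{\alpha'}W .
\]
The first two occur once for each $\alpha$ and contribute $C(R)\nnorm{W}_k$ to $\partial_\tau\nnorm{W}_k$. Terms of the third kind contribute $C(k,R)f\nnorm{W}_k$.

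We claim that all other terms are bounded by $C(k,R)\norm{W}_{k-1/2,\tau}$, where this is the $H^{k-1/2}$ norm formed with $|\cdot|_\tau$. If at most one $k_l$ exceeds $1$, this is immediate from (iii). Otherwise we split the factors with $k_l\ge2$ into Littlewood--Paley pieces of the bi-invariant Laplacian and group the result by the highest frequency $2^N$. By (iii), the factor that carries this frequency may be measured in $L^2$ with the norm $|\cdot|_\tau$, which gives $2^{N(k_l-k+1/2)}\norm{W}_{k-1/2,\tau}$. Each of the other split factors is $O(2^{N(k_{l'}-2)})$ in $L^\infty$, and there is at least one. The product carries a factor $2^{-N/2}$, and summing over $N$ proves the claim.

By interpolation, $C(k,R)\norm{W}_{k-1/2,\tau}\le\nnorm{W}_k+C'(k,R)\nnorm{W}_0$, with constants that do not depend on the inner product. Since $\nnorm{W}_0+\nnorm{F}_0\lesssim e^{\Lambda\tau}$, we obtain
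\[
\partial_\tau\nnorm{W}_k\le\bigl(C(R)+C(k,R)f\bigr)\nnorm{W}_k+C(k,R)e^{\Lambda\tau}.
\]
Gronwall's inequality and (ii) give the result with $a=C(R)+2\Lambda$.
\end{proof}

\begin{lem}\label{diff}
Suppose that $W$ solves \eqref{sys} and that $\tilde W$ solves it up to an error $\mathcal{R}$. If $k\ge5$, $\norm{\tilde W}_{C^{k+1}}\le R$ and $\norm{W-\tilde W}_{H^k}\le1$, then
\[
\bigl|\partial_\tau\nnorm{W-\tilde W}_k\bigr|\le C(k,R)\bigl(\nnorm{W-\tilde W}_k+e^{\Lambda\tau}\norm{\mathcal{R}}_{H^k}\bigr).
\]
The same holds for $k=0$ if $\norm{W}_{C^1},\norm{\tilde W}_{C^1}\le R$.
\end{lem}

\begin{proof}
Let $\xi=W-\tilde W$ and write the differences of the coefficients as integrals along the segment from $\tilde W$ to $W$. Then $Z^\alpha\xi$ solves \eqref{lin}, and $G$ consists of $Z^\alpha\mathcal{R}$ and of terms $\mathcal{M}$ whose arguments are derivatives of $\tilde W$ and $\xi$. At least one argument is a derivative of $\xi$, and none of these has order above $k$. We measure the highest derivative of $\xi$ in $L^2$ with the norm $|\cdot|_\tau$. The other derivatives of $\xi$ have order at most $(k+1)/2\le k-2$ and are bounded. Now apply \eqref{L2}.
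\end{proof}

\subsection{Global existence and asymptotics}

\begin{thm}\label{absthm}
Suppose that the assumptions of Section \ref{coeff} hold.
\begin{enumerate}[(a)]
\item For each $R>1$ there is a $k$, and then for each $R_1$ a time $T_1$, with the following property. Smooth data at a time $T\ge T_1$ with $\norm{W(T)}_{C^2}\le R-1$ and $\norm{W(T)}_{H^k}\le R_1$ generate a smooth solution on $[T,\infty)\times\Sigma$ that converges in $C^\infty$ as $\tau\to\infty$. The limit depends continuously on the data.
\item For each $W^\infty\in C^\infty(\Sigma,\Rbb^m)$ and all large $T$ there is exactly one smooth solution on $[T,\infty)\times\Sigma$ that converges to $W^\infty$ in $C^\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
\mbox{}

\step{The initial value problem}
As long as $\norm{W}_{C^2}\le R$, Lemma \ref{growth} and interpolation between $L^2$ and $H^k$ give
\[
\norm{W}_{C^{r+1}}\lesssim\norm{W}_{H^{r+3}}\lesssim e^{\sigma\tau/2}
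\]
whenever $k\ge(r+3)\max\{1,2a/\sigma\}$, with a constant that depends on $\norm{W(T)}_{H^k}$. Since $Z^\alpha$ commutes with $\partial_\tau+c^je_j$, integration along this vector field yields
\begin{equation}\label{low}
\norm{W(\tau)}_{C^r}\le\norm{W(T)}_{C^r}+C\int_T^\tau\Bigl(f\,(1+\norm{W}_{C^r})+e^{-\sigma\tau'/2}\Bigr)d\tau'.
\end{equation}
For $r=2$ and $T$ large the right side is less than $R$, so the solution is global. Then \eqref{low} bounds every $C^r$ norm, and $\partial_\tau W=O(f+e^{-\sigma\tau})$ in every $C^r$. Hence $W$ converges, uniformly for data that are bounded in $C^\infty$. Together with Cauchy stability this gives the continuity of the limit.

\step{The singular initial value problem}
If $G=O(e^{-\sigma\tau})$ in every $C^r$, then
\[
\partial_\tau W+c^je_jW=F(\tau,W)+G,\qquad W(\infty)=W^\infty,
\]
is an ODE with integrable right side along a convergent family of right translations. It has a unique solution for large $\tau$, and solutions with different sources satisfy $\norm{W-W'}_{C^r}\lesssim\int_\tau^\infty\norm{G-G'}_{C^r}$. Let $W_0$ be the solution for $G=0$ and $W_{l+1}$ the one for $G=A^j(\tau,W_l)e_jW_l$. By induction, $W_{l+1}-W_l$ and the error of $W_l$ in \eqref{sys} are $O(e^{-(l+1)\sigma\tau})$ in every $C^r$. The same induction shows that $W-W_l=O(e^{-(l+1)\sigma\tau})$ for any solution $W$ that converges to $W^\infty$. Two such solutions thus differ by less than any exponential, and Lemma \ref{diff} with $k=0$ shows that they coincide.

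To construct one, fix $k\ge5$, put $R=\norm{W^\infty}_{C^{k+1}}+1$, and take $l$ with $(l+1)\sigma>C(k,R)+2\Lambda$. Solve \eqref{sys} backwards from a time $T'$ with data $W_l(T')$. Lemma \ref{diff} and a continuity argument give
\[
\norm{W-W_l}_{H^k}\lesssim e^{(2\Lambda-(l+1)\sigma)\tau}
\]
on $[T,T']$, where $T$ and the constant are independent of $T'$. Letting $T'\to\infty$ along a subsequence gives a solution with the same bound on $[T,\infty)$. If $l$ is large, the uniqueness argument shows that the solutions obtained for different $k$ agree for large $\tau$. So the solution is smooth and converges in every $H^k$.
\end{proof}

\section{Perfect fluids on Mixmaster spacetimes}

\subsection{Mixmaster spacetimes}
A \emph{Mixmaster spacetime} is a solution of Einstein's vacuum equations of the form
\[
g=-dt\otimes dt+\sum_ia_i(t)^2\,\omega^i\otimes\omega^i .
\]
The directions $e_i$ are its \emph{Kasner axes}. We work in the region where the mean curvature $\theta=\partial_t\ln(a_1a_2a_3)$ is positive, and use the time
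\[
\tau=-\ln(a_1a_2a_3),
\]
which tends to $\infty$ at the big bang. A prime denotes $d/d\tau$. From now on sums over Latin indices are written out. For $\{i,j,k\}=\{1,2,3\}$ we set
\[
\beta_i=-\ln a_i,\quad p_i=\beta_i',\quad J=\theta e^{-\tau},\quad E_i=\frac1{\theta a_i}=\frac{a_ja_k}J,\quad N_i=\frac{a_i^2}J .
\]
The $p_i$ are the instantaneous Kasner exponents. They sum to $1$, and the vacuum equations give
\begin{equation}\label{constr}
(\ln J)'=\sum_ip_i^2-1=\sum_{i<j}N_iN_j-\frac12\sum_iN_i^2 .
\end{equation}
Mixmaster spacetimes form a four parameter family, and ``almost every'' refers to Lebesgue measure on it. The next proposition is proved in Appendix \ref{app}.

\begin{prop}\label{mix}
Almost every Mixmaster spacetime has the following properties, for each choice of $\{i,j,k\}=\{1,2,3\}$.
\begin{enumerate}
\item[\textup{(M1)}] For large $\tau$,
\[
|p_i|+N_i\lesssim1,\quad \tau^{-8}\lesssim J\lesssim1,\quad a_ja_k\le e^{-\tau^{1/10}},\quad \int_\tau^\infty E_i\lesssim\tau^CE_i(\tau).
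\]
\item[\textup{(M2)}] There are $\tau_n\to\infty$ and $M_n\to\infty$ such that $(\beta_j+\beta_k)(\tau_n)\ge\frac23\tau_n$ and $(p_i,p_j,p_k)\to(1,0,0)$ uniformly on $[\tau_n,M_n\tau_n]$.
\end{enumerate}
\end{prop}

We call such a spacetime \emph{typical}. By (M1), the $a_i$ are bounded, the $E_i$ are bounded and integrable, the functions $a_i,\theta,E_i$ have bounded logarithmic derivatives, and
\begin{equation}\label{EE}
E_iE_j=a_ke^{-\tau}J^{-2}\lesssim\tau^{16}e^{-\tau},\qquad i\ne j .
\end{equation}

\subsection{The Euler equations}
Let $P=K\rho$ with $0<K<1$ and $\rho>0$. In terms of the unit velocity $u$, the number density $n=\rho^{1/(1+K)}$ and $h=n^K$, the Euler equations are
\begin{equation}\label{euler}
\nabla_\alpha(nu^\alpha)=0,\qquad \mathcal{L}_u(hu^\flat)=-dh .
\end{equation}
Write $u=\Gamma\partial_t+\sum_iu_ia_i^{-1}e_i$ and $v_i=u_i/\Gamma$, so that $\Gamma^{-2}=1-|v|^2$. Our unknown is $W=(\nu,w_1,w_2,w_3)$, where
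\[
e^\nu=n\Gamma a_1a_2a_3,\qquad w_i=ha_iu_i .
\]
We also use
\begin{equation}\label{aux}
\lambda=\nu-\ln\Gamma=\ln n-\tau,\quad b=\frac{e^{K\tau}}\theta,\quad
q_i=\Gamma^{-K}u_i=\frac{E_iw_i}{b\,e^{K\nu}},\quad \kappa_i=\sqrt{1-v_i^2}.
\end{equation}
Since $K<1$, the map $(u_i)\mapsto(q_i)$ is a diffeomorphism of $\Rbb^3$, with $\Gamma^{1-K}\approx1+|q|$. Thus $W\in\Rbb^4$ determines the state of the fluid. Note that $e^{-(1-K)\tau}\lesssim b\lesssim\tau^8e^{-(1-K)\tau}$. With $D=\partial_\tau-\sum_jE_jv_je_j=-(\theta\Gamma)^{-1}u$, the equations \eqref{euler} become
\begin{equation}\label{eulerW}
D\nu=\sum_jE_je_jv_j,\qquad Dw_i=\frac{Kh}{\theta\Gamma}\,e_i\lambda+\sum_{j,k}\epsilon_{ijk}E_jv_jw_k .
\end{equation}

A smooth solution on $[\tau_0,\infty)\times\Sigma$ has \emph{BKL asymptotics} if $W(\tau)$ converges in $C^\infty$ as $\tau\to\infty$. The limit $W^\infty=(\nu^\infty,w^\infty)$ is its \emph{asymptotic data}. A pair $(\nu,w)$ is \emph{non-degenerate} if $w_1w_2w_3$ has no zero. A solution is \emph{stable} if all data in a neighbourhood of $W(\tau_0)$ generate solutions on $[\tau_0,\infty)\times\Sigma$. Data \emph{break down} if, for some finite $\tau_1$, they admit no $C^1$ solution on $[\tau_0,\tau_1]\times\Sigma$.

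\begin{thm}\label{main}
The following holds on every typical, and hence on almost every, Mixmaster spacetime, for every $K\in(0,1)$.
\begin{enumerate}[(i)]
\item Let $W_*\in C^\infty(\Sigma,\Rbb^4)$ be non-degenerate and let $T$ be large enough. Then exactly one solution on $[T,\infty)\times\Sigma$ has BKL asymptotics with $W^\infty=W_*$. Also, the solution with $W(T)=W_*$ exists on $[T,\infty)\times\Sigma$ and has BKL asymptotics with non-degenerate $W^\infty$.
\item The data at $\tau_0$ whose solutions have BKL asymptotics with non-degenerate $W^\infty$ form an open set, on which $W^\infty$ is continuous. For each such solution and each $i$ there is a sequence of times tending to $\infty$ along which $|v_i|\to1$ uniformly on $\Sigma$.
\item Let $\hat W$ be a solution on $[\tau_0,\infty)\times\Sigma$ with BKL asymptotics, and suppose that $\hat w_i^\infty(x_0)=0$ for some $i$ and $x_0$. Then $e_i^r\hat w_i^\infty(x_0)=0$ for all $r$, and every neighbourhood of $\hat W(\tau_0)$ contains a non-empty open set of data that break down. If $\hat W$ is irrotational, this set contains irrotational data.
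\end{enumerate}
In particular, a solution with BKL asymptotics is stable if and only if its asymptotic data are non-degenerate.
\end{thm}

\begin{rem}\mbox{}
\begin{enumerate}[(i)]
\item Pairs $(\nu,w)$ that are non-degenerate, or have a point where $w_i=0\ne e_iw_i$ for some $i$, form an open and dense set. The theorem says that all pairs of the first kind, and none of the second, occur as asymptotic data.
\item If the flow is irrotational, that is $d(hu^\flat)=0$, then $\sum w_i^\infty\omega^i$ is exact and so has a zero. Hence no irrotational solution with BKL asymptotics is stable, and such solutions are nowhere dense among irrotational data.
\item Every homogeneous solution has BKL asymptotics, because $\nu$ and $|w|$ are conserved and the $E_i$ are integrable. So the theorem decides the stability of all of them.
\item The metric is prescribed, as in \cite{BOO,BO1,Be}. This is consistent with the BKL picture, since $\rho\Gamma^2/\theta^2\lesssim(b+\sum E_i)/J\to0$ for solutions with BKL asymptotics, but we prove nothing about the coupled system. We also do not identify the singularity that forms in part (iii), although we expect a shock.
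\end{enumerate}
\end{rem}

The remainder of this section contains the proof. By Cauchy stability we may assume that $\tau_0$ is large.

\subsection{Global existence}
Fix signs $s_i=\pm1$, write $w_i=s_ie^{z_i}$, and regard $(\nu,z)\in\Rbb^4$ as the unknown. We verify the assumptions of Section \ref{coeff}. Let $\xi=(\xi_0,\dots,\xi_3)$ be a variation of $(\nu,z)$, and let $Q$ be the symmetric matrix of the form
\[
Q(\xi,\xi)=\sum_iv_i^2\xi_i^2+\Gamma^2\sum_{i<l}v_i^2v_l^2(\xi_i-\xi_l)^2 .
\]
From $d\ln|u_i|=dz_i-Kd\lambda$ and $d\ln\Gamma=\sum v_i^2\,d\ln|u_i|$ we find
\begin{equation}\label{dv}
d\lambda[\xi]=\frac{\xi_0-\sum v_i^2\xi_i}{1-K|v|^2},\qquad
dv_j[\xi]=v_j\Bigl(\frac{\xi_j-Kd\lambda[\xi]}{\Gamma^2}+\sum_lv_l^2(\xi_j-\xi_l)\Bigr).
\end{equation}
Put $\zeta_j=h/(\theta\Gamma w_j)=E_j/(\Gamma^2v_j)$. Then \eqref{eulerW} has the form \eqref{sys} with
\[
c^j=-E_js_j,\quad A^j=E_j(v_j-s_j)\,\mathrm{Id}+B^j,\quad F_0=0,\quad F_i=\sum_{j,k}\epsilon_{ijk}E_jv_j\frac{w_k}{w_i},
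\]
where
\[
(B^j\xi)_0=E_j\,dv_j[\xi]=\zeta_j\bigl((Q\xi)_j-Kv_j^2d\lambda[\xi]\bigr),\qquad (B^j\xi)_i=K\delta_{ij}\zeta_j\,d\lambda[\xi].
\]

Let $\mathcal{P}$ be the algebra of polynomials in $v$ and $(1-K|v|^2)^{-1}$. Its elements are bounded. By \eqref{dv}, it is closed under differentiation in $(\nu,z)$ and contains the first derivatives of $\lambda$, $\ln\Gamma$ and $\ln|v_i|$. Consequently:
\begin{quote}
$(*)$\quad Differentiating a monomial in $\Gamma^{\pm1},v_i^{\pm1},w_i^{\pm1}$ any number of times in $(\nu,z)$ multiplies it by an element of $\mathcal{P}$.
\end{quote}
Likewise, one derivative in $\tau$ multiplies it by a bounded function, because the $p_i$ are bounded.

\step{Assumption (i)}
Take $f=\sum E_j$ and $\sigma=(1-K)/3$. The bounds for $c^j$ and $F$ are clear, and $|\zeta_j|\lesssim b$. Since $\kappa_j^2=\Gamma^{-2}+\sum_{l\ne j}v_l^2$, it follows from \eqref{dv} and $(*)$ that $v_j-s_j$ and all its derivatives are $O(\kappa_j^2)$. By \eqref{aux}, $\Gamma\ge|q_j|\gtrsim E_j/b$ and $|v_l|\le|q_l/q_j|\lesssim E_l/E_j$. Hence $E_j\kappa_j\lesssim b+\sum_{l\ne j}E_l$, and \eqref{EE} gives
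\[
(E_j\kappa_j)^2\lesssim E_jb+\sum_{l\ne j}E_jE_l\lesssim e^{-2\sigma\tau}.
\]
This proves the bounds for $A^j$.

\step{Assumption (ii)}
Define
\begin{equation}\label{symm}
S(\xi,\xi)=K(1-K|v|^2)\,d\lambda[\xi]^2+Q(\xi,\xi)\approx\xi_0^2+Q(\xi,\xi).
\end{equation}
We have $(1-K|v|^2)d\lambda[B^j\xi]=\zeta_j((Q\xi)_j-2Kv_j^2d\lambda[\xi])$, and therefore
\[
S(B^j\xi,\eta)=K\zeta_j\bigl((Q\xi)_j\,d\lambda[\eta]+(Q\eta)_j\,d\lambda[\xi]-2Kv_j^2\,d\lambda[\xi]\,d\lambda[\eta]\bigr).
\]
This is symmetric. The bounds on $S$ and its derivatives follow from $(*)$, and the comparison with $|\xi|$ follows from $|\beta_i|\lesssim\tau$.

\step{Assumption (iii)}
Let $|\xi|_\tau\le1$ and $|\eta|\le1$, and let $\iota_0,\dots,\iota_3$ be the standard basis of $\Rbb^4$. By \eqref{symm},
\begin{equation}\label{dual}
|\xi_0|\lesssim1,\quad|\xi_i|\lesssim\frac1{|v_i|},\quad|\xi_i-\xi_l|\lesssim\frac1{\Gamma|v_iv_l|},\quad|\iota_0|_\tau\lesssim1,\quad|\iota_i|_\tau\lesssim\Gamma|v_i| .
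\end{equation}
Each term of $d\lambda[\xi]$ and of $d\ln\Gamma[\xi]$ is thus $O(1)$, and each term of $dv_j[\xi]$ is $O(1/\Gamma)$. Since $|\zeta_j\iota_j|_\tau\lesssim E_j$, we get $|A^j\xi|_\tau\lesssim E_j$. As $|\eta|_\tau\lesssim\Gamma$, the same bound holds for all terms of $\partial_WA^j(\xi)\eta$ but one. The exception arises from differentiating $1/w_j$ in $\zeta_j$, and it is controlled by $|\zeta_j\xi_j\iota_j|_\tau\lesssim\Gamma|\zeta_j|\lesssim b$. Finally, $\partial_WF(\xi)$ consists of bounded multiples of
\[
E_j\,dv_j[\xi]\,\iota_i,\qquad E_jv_j(\xi_j-\xi_i)\iota_i,\qquad E_jv_j(\xi_k-\xi_j)\iota_i
\]
with $i,j,k$ distinct. The first two are $O(E_j)$. The third is bounded by a multiple of $E_j|v_i/v_k|\approx E_ja_k/a_i=N_k\lesssim1$.

All of these estimates were obtained term by term from \eqref{dual}, with vectors and covectors that do not depend on $(\nu,z)$. By $(*)$ they survive further differentiation in directions of bounded Euclidean length. This proves (iii).

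\medskip
Part (i) of Theorem \ref{main} now follows from Theorem \ref{absthm}. If a solution has non-degenerate asymptotic data, then $(\nu,z)$ is defined and bounded in $C^\infty$ for large $\tau$. So Theorem \ref{absthm}(a) at a late time, together with Cauchy stability up to that time, gives the openness and continuity in part (ii).

For the last claim of part (ii), and for later use, we record what (M2) says for $i=1$. Fix $M\ge M_0:=8/K$ and put $\ep=e^{-\tau_n}$. On $[\tau_n,2M\tau_n]$ the functions $\beta_2,\beta_3$ change by $o(\tau_n)$, and all $\beta_i$ are bounded below. Hence, for large $n$ and $\tau\in[M_0\tau_n,2M\tau_n]$,
\begin{equation}\label{era}
\ep^2\le E_1\le\ep^{3/5},\qquad E_2,E_3\le\ep^{-2}e^{-\tau}\lesssim\ep^6b,\qquad |(\ln E_1)'|+\sum_kN_k=o(1).
\end{equation}
The last relation uses \eqref{constr} and $N_jN_k=E_i^2$. If $(1-K)M>2$, then at $\tau=M\tau_n$ we have $|q_1|\to\infty$ and $q_2,q_3\to0$. So $|v_1|\to1$, and the other axes are treated in the same way.

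\subsection{Estimates for solutions with BKL asymptotics}
In this subsection $W$ is an arbitrary solution with BKL asymptotics, and the $w_i$ may vanish. For a variation $\delta W$ put $y_i=\delta w_i/(ha_i)$. Then
\begin{equation}\label{var}
\delta\lambda=\frac{\delta\nu-v\cdot y/\Gamma}{1-K|v|^2},\quad
\delta u_i=y_i-Ku_i\,\delta\lambda,\quad
\delta v=\frac{y-(v\cdot y)v}\Gamma-\frac{K\delta\lambda}{\Gamma^2}\,v .
\end{equation}
With $\eta=K/(1-K|v|^2)$, the pressure term in \eqref{eulerW} is therefore
\begin{equation}\label{press}
\frac{Kh}{\theta\Gamma}e_i\lambda=\eta\Bigl(be^{K\nu}\Gamma^{-1-K}e_i\nu-\Gamma^{-2}\sum_jE_jv_je_iw_j\Bigr).
\end{equation}
So $w_1$ satisfies the scalar equation
\begin{equation}\label{Leq}
Lw_1=R_1,\qquad L=\partial_\tau-E_1\psi\,e_1,\qquad\psi=\frac{(1-K)v_1}{1-K|v|^2},
\end{equation}
where
\[
R_1=\eta be^{K\nu}\Gamma^{-1-K}e_1\nu+\sum_{j=2,3}E_jv_j\Bigl(e_jw_1-\eta\Gamma^{-2}e_1w_j+\sum_k\epsilon_{1jk}w_k\Bigr).
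\]
We have $|\psi|\le1$ and $|R_1|\lesssim b+E_2+E_3$. By (M1), the integral curve of $L$ through $(\tau,x)$ converges to a point $x'$ on the $e_1$-orbit of $x$. Its displacement along this orbit is $O(\tau^CE_1)$, and
\begin{equation}\label{char}
|w_1(\tau,x)-w_1^\infty(x')|\lesssim\tau^C(b+E_2+E_3).
\end{equation}

We measure tensors in the rest frame of the fluid, that is, in the norm $|\cdot|_u$ of the Riemannian metric $g+2u^\flat\otimes u^\flat$. Let $V=u/h$.

\begin{lem}\label{typeI}
We have $|\nabla V|_u\lesssim\theta\Gamma|V|_u$. Moreover, at all times at which $E_1\ge E_2,E_3$,
\begin{equation}\label{Gbnd}
\kappa_1^2\,\Gamma^{K-1}|G|\lesssim1,\qquad\text{where}\quad G=E_1^2b^{-1}e_1w_1 .
\end{equation}
\end{lem}

\begin{proof}
It suffices to consider a large time at which $E_1$ is the largest of the $E_i$. We work within unit distance of this time, where $E_2,E_3\lesssim E_1$. From $\Gamma^{1-K}\lesssim1+E_1/b=1+e^{(1-K)\tau}a_2a_3$ we get $\Gamma\lesssim e^{\tau-\tau^{1/10}}$, so \eqref{EE} gives
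\begin{equation}\label{offdiag}
\Gamma^KE_iE_j/b\lesssim1,\qquad(i,j)\ne(1,1).
\end{equation}
For the variation $\delta=E_je_j$ we have $y_i=e^{-K\nu}\Gamma^KE_iE_jb^{-1}e_jw_i$. This is bounded unless $i=j=1$, in which case it equals $y_*:=e^{-K\nu}\Gamma^KG$.

\step{A Riccati equation}
Let $\tilde q_i=E_iw_i/b=e^{K\nu}q_i$. By \eqref{eulerW}, \eqref{press}, \eqref{Leq} and \eqref{offdiag},
\[
|L\tilde q_1|\lesssim|\tilde q_1|+1,\qquad|L\tilde q_j|\lesssim|\tilde q_j|+\Gamma^{-K},\quad j=2,3 .
\]
Since $\Gamma^{1-K}\approx1+|\tilde q|$ and $\Gamma^{1-K}\kappa_1\approx\Gamma^{-K}+|\tilde q_2|+|\tilde q_3|$, both $\Gamma$ and $\kappa_1$ change by bounded factors along the integral curves of $L$ in unit time.

Now let $\delta=E_1e_1$. Differentiating \eqref{Leq} gives
\[
LG=(\delta\psi)G+E_1b^{-1}\delta R_1+O(|G|).
\]
By \eqref{var}, $\delta v$ and $\delta\ln\Gamma$ are $O(1+|G|)$. With \eqref{offdiag} this shows that $E_1b^{-1}\delta R_1=O(1+|G|)$. Also by \eqref{var},
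\[
\delta\psi=\frac{1-K}{1-K|v|^2}\Bigl[\kappa_1^2+\frac{\eta v_1^2}{\Gamma^2}\Bigl(1+\frac2{1-K|v|^2}\Bigr)\Bigr]\frac{y_*}\Gamma+O(1),
\]
and the bracket is comparable to $\kappa_1^2$ because $\kappa_1\ge1/\Gamma$. Thus
\[
LG=\mathfrak{a}G^2+O(1+|G|),\qquad 0<\mathfrak{a}\approx\kappa_1^2\Gamma^{K-1}\le1,
\]
where $\mathfrak a$ changes by a bounded factor in unit time. If $\mathfrak{a}|G|$ were large at some point, then $G$ would blow up in less than unit time, forwards if $G>0$ and backwards if $G<0$. This proves \eqref{Gbnd}, which says that $\kappa_1^2|y_*|\lesssim\Gamma$.

\step{The gradient bound}
Let $X=\sum X_ja_j^{-1}e_j$ be tangent to a slice, with $|X|_u\le1$. Then $\sum X_j^2\le1$ and $|\sum u_jX_j|\le1$, so $|X_1|\lesssim\kappa_1$. For $\delta=\theta^{-1}X$ we have $y=(X_1y_*,0,0)+O(1)$, and \eqref{var} gives
\[
|\delta\lambda|+\bigl(|\delta u|^2-(v\cdot\delta u)^2\bigr)^{1/2}\lesssim1+\kappa_1^2|y_*|\lesssim\Gamma .
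\]
The square root is the $g$-length of the variation of the unit vector $u$. The connection coefficients of the frame $(\partial_t,a_j^{-1}e_j)$ are $\theta$ times linear combinations of the $p_i$ and $N_i$. So they contribute to $\nabla_Xu$ a vector that is orthogonal to $u$ and has $g$-length $O(\theta\Gamma)$. Hence $|\nabla_XV|_u\lesssim\theta\Gamma|V|_u$.

For the remaining direction we use the Frauendiener--Walton form \cite{Fr,Wa} of \eqref{euler},
\begin{equation}\label{FW}
\mathbb{A}^\gamma_{\alpha\beta}(V)\nabla_\gamma V^\beta=0,\quad
\mathbb{A}^\gamma_{\alpha\beta}(V)=\Bigl(3+\frac1K\Bigr)\frac{V_\alpha V_\beta}{|V|_u^2}V^\gamma+g_{\alpha\beta}V^\gamma+2\delta^\gamma_{(\alpha}V_{\beta)} .
\end{equation}
Let $Y=Y_0u+Y_\perp$ with $Y_\perp\perp u$, and let $\xi$ be a causal covector with $\xi(u)>0$. Then
\begin{equation}\label{pos}
\xi_\gamma\mathbb{A}^\gamma(Y,Y)=|V|_u\Bigl(\xi(u)\bigl(K^{-1}Y_0^2+|Y_\perp|^2\bigr)-2Y_0\,\xi(Y_\perp)\Bigr)\approx|V|_u|\xi|_u|Y|_u^2,
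\end{equation}
because $K<1$. Taking $\xi=dt$, we see that \eqref{FW} bounds $|\nabla V|_u$ by the tangential derivatives.
\end{proof}

\begin{lem}\label{flat}
If $w_1^\infty(x_0)=0$, then $e_1^rw_1^\infty(x_0)=0$ for all $r$.
\end{lem}

\begin{proof}
Take $M\ge M_0$ with $(1-K)M>2r+2$, and let $\tau=M\tau_n$. On the $e_1$-orbit of $x_0$, the map $x\mapsto x'$ is a uniform limit of homeomorphisms of a circle, so it is onto. Choose $x_n$ with $x_n'=x_0$. Then $x_n\to x_0$, and by \eqref{era} and \eqref{char}, $|\tilde q_1(\tau,x_n)|\lesssim\tau^CE_1\to0$. Since $q_2$ and $q_3$ are small, \eqref{Gbnd} gives $|E_1e_1\tilde q_1|=|G|\lesssim1$ wherever $|\tilde q_1|\le1$. Hence $|w_1|\le b/E_1$ on an arc of length $cE_1$ about $x_n$. As $e_1^{r+1}w_1$ is bounded, interpolation on this arc gives
\[
|e_1^rw_1(\tau,x_n)|\lesssim bE_1^{-r-1}+E_1\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{lem}\label{back}
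For each $k\ge5$ there is a constant $C_k$ with the following property. If $\tau_1\ge\tau_0$ and the smooth data $\tilde W(\tau_1)$ satisfy $\delta:=e^{C_k\tau_1}\norm{\tilde W(\tau_1)-W(\tau_1)}_{H^k}\le1$, then the solution $\tilde W$ exists on $[\tau_0,\tau_1]\times\Sigma$ and $\norm{\tilde W(\tau_0)-W(\tau_0)}_{H^k}\le\delta$.
\end{lem}

\begin{proof}
Let $\Theta$ denote any quantity of the form $e^{C\tau_1}$. On $[\tau_0,\tau_1]$, the functions $a_i^{\pm1}$, $\theta^{\pm1}$, $h^{\pm1}$, $\Gamma$, and each covariant derivative of $V$ and of the curvature, are bounded by $\Theta$. Put $Y=\tilde V-V$ and $Y_l=\nabla^lY$, and let $\norm{Y_l}$ be the $L^2$ norm of $|Y_l|_u$ on a slice. We make the bootstrap assumption $\sum_{l\le k}\norm{Y_l}\le\Theta^{-1}$ for a suitably large $\Theta$. Since time derivatives can be eliminated by means of the equations, $\sum_{l\le k}\norm{Y_l}$ and $\norm{\tilde W-W}_{H^k}$ then agree up to a factor $\Theta$.

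Differentiating $\mathbb{A}^\gamma(\tilde V)\nabla_\gamma Y=-(\mathbb{A}^\gamma(\tilde V)-\mathbb{A}^\gamma(V))\nabla_\gamma V$, and using that $\mathbb{A}$ is homogeneous of degree one, we obtain $\mathbb{A}^\gamma(\tilde V)\nabla_\gamma Y_l=H_l+H_l'$ with
\[
|H_l|_u\lesssim|\nabla V|_u|Y_l|_u,\qquad
\norm{H_l'}\le\Theta\sum_{l'<l}\norm{Y_{l'}}+\Theta\Bigl(\sum_{l'\le k}\norm{Y_{l'}}\Bigr)^2 .
\]
Let $\Ec_l^2$ be the flux through a slice of the current $\mathbb{A}^\gamma(\tilde V)(Y_l,Y_l)$, in which the derivative indices are contracted with $g+2u^\flat\otimes u^\flat$. By \eqref{pos}, its density is comparable to $\Gamma|V|_u|Y_l|_u^2$. The divergence of the current is $O(|\nabla V|_u|Y_l|_u^2)$, apart from products of $Y_l$ with terms of the type $H_l'$. Since $d\tau=-\theta\,dt$, Lemma \ref{typeI} gives
\[
|\Ec_l'|\le C\Ec_l+\Theta\sum_{l'<l}\Ec_{l'}+\Theta\Bigl(\sum_{l'\le k}\Ec_{l'}\Bigr)^2 .
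\]
The sum $\Ec=\sum_l\Theta^{-l}\Ec_l$ therefore satisfies $|\Ec'|\le C\Ec+\Theta^{2k+1}\Ec^2$. If $C_k$ is large, then $\Ec\le e^{(C+1)\tau_1}\Ec(\tau_1)$. This improves the bootstrap assumption and proves the lemma.
\end{proof}

\subsection{Breakdown}
We now prove part (iii) of Theorem \ref{main}, taking $i=1$. Its first claim is Lemma \ref{flat}. In the variables $U=(\nu,q)$, the system \eqref{eulerW} consists of $D\nu=\sum E_je_jv_j$ and
\begin{equation}\label{qeq}
Dq_i=\Bigl(p_i-K-K\sum_jE_je_jv_j\Bigr)q_i+K\Gamma^{-1-K}E_ie_i\lambda+\sum_{j,k}\epsilon_{ijk}N_kv_jq_k .
\end{equation}
We write it as
\begin{equation}\label{Ueq}
\partial_\tau U=\sum_j\Ac^j(q)E_je_jU+\Dc U+\Nc(\tau,q),\quad\Dc=\operatorname{diag}(0,p_1-K,p_2-K,p_3-K).
\end{equation}
The term $\Nc$ carries a factor $N_k$ and vanishes to second order at $q=0$, and
\[
\Ac^1(0)(\delta\nu,\delta q)=(\delta q_1,K\delta\nu,0,0).
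\]
The form \eqref{symm} equals
\[
S(q)=K\delta\lambda^2+2K\Gamma^{-1}(v\cdot\delta u)\,\delta\lambda+|\delta u|^2-(v\cdot\delta u)^2 .
\]
As a form in $\delta U$ it depends only on $q$, and it is smooth and positive definite for all $q\in\Rbb^3$. By continuity it symmetrizes the $\Ac^j(q)$ for all $q$.

\step{Parameters and coordinates}
Fix $k\ge5$ and let $C_k$ be the constant of Lemma \ref{back} for $\hat W$. Choose $M$ and $\gamma>0$ with
\[
\tfrac12(1-K)(M-M_0)\ge C_kM_0+5,\qquad\gamma\le\min\Bigl\{\frac{1-K}5,\frac1{10M}\Bigr\}.
\]
Below we choose, in this order, a large amplitude $A=A(K)$, a large integer $s$ and a small $\mu>0$, and finally let $n\to\infty$. Constants may depend on $M,\gamma,A,s$, but not on $\mu$ or $n$. Put
\[
\tau_a=M_0\tau_n,\quad\tau_b=M\tau_n,\quad\ell(\tau)=\mu^{-1}E_1(\tau_b)e^{\gamma(\tau_b-\tau)},\quad\ell_\perp(\tau)=e^{-(1-K/2)\tau}.
\]
By \eqref{era}, on $[\tau_a,\tau_b]$ we have $\ell_\perp\le\ep^2\le\ell\le\ep^{1/3}$ and $\ell_\perp\lesssim b$. We parametrize a shrinking neighbourhood of $x_0$ by
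\[
X\longmapsto x_0\exp\bigl(\ell_\perp(X_2e_2+X_3e_3)\bigr)\exp(\ell X_1e_1),\qquad X\in B=\{|X|\le1\}.
\]
In these coordinates $\partial_\tau$ becomes $\partial_\tau+\Xc$, where $\Xc=\gamma X_1\partial_1+(1-\frac K2)(X_2\partial_2+X_3\partial_3)$. Moreover,
\[
E_1e_1=m\,\partial_1,\qquad m=E_1/\ell\le\mu e^{-\gamma(\tau_b-\tau)/2},
\]
and the vector fields $E_2e_2$ and $E_3e_3$ are $O(\ep)$ in every $C^r(B)$.

We claim that the given solution is almost at rest in this region:
\begin{equation}\label{rest}
\norm{\hat q}_{C^r(B)}+\norm{\partial_X\hat\nu}_{C^r(B)}\lesssim\ep^{1/3}\quad\text{for every }r.
\end{equation}
For $\hat\nu,\hat q_2,\hat q_3$ this follows from \eqref{era}. For $\hat q_1$, Lemma \ref{flat} and \eqref{char} give $|\hat w_1|\lesssim\tau^Cb+\ell_\perp+\ep^{r/3}$ for every $r$, so $|\hat w_1|\lesssim\tau^Cb$. The $X$-derivatives of $\hat w_1$ of order $r\ge3M$ are $O(\ell^r)=O(b)$. By interpolation all its $X$-derivatives are $O(\tau^Cb)$, and so $\hat q_1=O(\tau^CE_1)$ in every $C^r(B)$.

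\step{The perturbation}
Define $\varrho$ and $\phi$ by
\[
\varrho'=(p_1-K-\gamma)\varrho,\quad\varrho(\tau_b)=A,\qquad\phi'=m\varrho,\quad\phi(\tau_a)=0 .
\]
Then $\phi=O(\mu)$, and $U_0=(\phi,\varrho X_1,0,0)$ solves
\[
(\partial_\tau+\Xc)U_0=m\Ac^1(0)\partial_1U_0+\Dc U_0 .
\]
The function $x=\ell X_1$ is a coordinate near $x_0$ that does not depend on $\tau$ or $n$, and $e_1x=1$. Let $\chi$ be a fixed cut-off that equals $1$ near $x_0$. At time $\tau_a$ we take
\begin{equation}\label{pert}
\nu=\hat\nu,\qquad w_i=\hat w_i+\xi\,e_i(\chi x^2/2),\qquad\xi=\frac{\varrho\,b\,e^{K\hat\nu(x_0)}}{\ell E_1}\bigg|_{\tau_a}.
\end{equation}
Since $\xi\lesssim\ep^{(1-K)(M-M_0)/2-4}\le\ep\,e^{-C_k\tau_a}$, Lemma \ref{back} shows that this solution extends back to $\tau_0$, where it differs from $\hat W$ by $O(\ep)$ in $H^k$. The perturbation of $\sum w_i\omega^i$ is exact, so the solution is irrotational if $\hat W$ is.

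Let $\mathcal{O}_n$ be the set of smooth data at $\tau_0$ whose solutions reach $\tau_a$ and differ there from \eqref{pert} by less than $e^{-\tau_n^2}$ in $H^s$. It is open by Cauchy stability. As $k$ is arbitrary, it suffices to prove that all data in $\mathcal{O}_n$ break down when $n$ is large. Suppose instead that, for infinitely many $n$, some data in $\mathcal{O}_n$ have a solution $U$ up to the time $\tau_b+1/\mu$.

\step{Amplification}
The remainder $Y=U-\hat U-U_0$ satisfies on $[\tau_a,\tau_b]\times B$
\[
(\partial_\tau+\Xc)Y=\sum_j\Ac^j(q)E_je_jY+\Dc Y+R,
\]
where
\begin{align*}
R={}&\sum_j\bigl(\Ac^j(q)-\Ac^j(\hat q)\bigr)E_je_j\hat U+m\bigl(\Ac^1(q)-\Ac^1(0)\bigr)\partial_1U_0\\
&+\sum_{j=2,3}\Ac^j(q)E_je_jU_0+\Nc(\tau,q)-\Nc(\tau,\hat q).
\end{align*}
Put
\[
\Ec_0=\norm{Y}_{L^\infty(B)},\qquad\Ec_s^2=\sum_{|\alpha|=s}\int_BS(q)(\partial^\alpha Y,\partial^\alpha Y)\,dX,\qquad\Ec=\Ec_0+\Ec_s .
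\]
By \eqref{era}, \eqref{rest} and \eqref{pert}, $\Ec(\tau_a)\lesssim\ep^{1/3}\varrho(\tau_a)$. We make the bootstrap assumption $\Ec\le\sqrt\mu\,\varrho$. For small $\mu$ it implies $\Ec\approx\norm{Y}_{H^s(B)}$ and $\norm{Y}_{C^1}\le1$. For large $n$, \eqref{rest} and Moser's inequality then give
\[
\norm{R}_{H^s(B)}\lesssim\mu\varrho^2+\ep^{1/3}\varrho .
\]

The backward integral curves of $\partial_\tau+\Xc$ stay in $B$, and $\Dc\le1-K+o(1)$. Hence, in the sense of upper derivatives,
\[
\Ec_0'\le(1-K+o(1))\Ec_0+C(m+\ep)\Ec+C\norm{R}_{H^s}.
\]
In the energy identity for $\Ec_s$ the boundary term has a good sign, because $\Xc$ points outwards with normal speed at least $\gamma$ while all other speeds are $O(\mu)$. Commuting $\partial^\alpha$ with $\Xc$ produces a damping term with coefficient at least $\gamma s$. The terms coming from $\Dc$, $\operatorname{div}\Xc$ and $(\partial_\tau+\Xc)S(q)$ produce a growth rate that is bounded in terms of $A$ and $K$ alone. We choose $s\ge6$ so that $\gamma s$ exceeds it. Then
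\[
\Ec_s'\le C(m+\ep)\Ec+C\norm{R}_{H^s}.
\]
Adding the two inequalities, we find for large $n$
\[
(\Ec/\varrho)'\le(2\gamma+Cm)\,\Ec/\varrho+C(\mu\varrho+\ep^{1/3}).
\]
Since $\int m\lesssim1$ and $\varrho'/\varrho\ge3\gamma$, it follows that $\Ec/\varrho\lesssim\mu+\ep^{1/3-2\gamma M}\lesssim\mu$. This improves the bootstrap assumption when $\mu$ is small. The system \eqref{Ueq} allows us to subtract the constant $\hat\nu(\tau_b,x_0)$ from $\nu$, and after doing so we have
\begin{equation}\label{profile}
\norm{U(\tau_b)-(0,AX_1,0,0)}_{H^s(B)}\lesssim\mu .
\end{equation}

The backward flow lines of $D$ also stay in $B$. For $i=2,3$, the coefficient of $q_i$ in \eqref{qeq} is at most $-K/2$, and the other terms and the initial values are $o(1)$. So $q_2,q_3\to0$ uniformly. Along a subsequence, $U(\tau_b)$ therefore converges in $H^{s-1}(B)$ to a limit that satisfies \eqref{profile} and has $q_2=q_3=0$.

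\step{Two supersonic streams}
From now on we freeze the coordinates $X$ at the time $\tau_b$ and use $\bar\tau=\tau-\tau_b\in[0,1/\mu]$. We cut off the vector fields $E_2e_2$ and $E_3e_3$ outside $B$ to obtain a system on $\Rbb^3$. By \eqref{era}, its coefficients converge, with all $X$-derivatives, to those of
\begin{equation}\label{limit}
\partial_{\bar\tau}U=\mu\Ac^1(q)\partial_1U+\operatorname{diag}(0,1-K,-K,-K)\,U .
\end{equation}
Let $\chi_+$ be a cut-off that equals $1$ on the ball of radius $\frac14$ about $(\frac12,0,0)$ and is supported in the concentric ball of radius $\frac13$. Let $U^+_n$ be the solution of the $n$th system with the data $\chi_+U(\tau_b)+(1-\chi_+)(0,A/2,0,0)$, and let $U^+$ be the solution of \eqref{limit} with the limit of these data. For small $\mu$, the limit data satisfy $q_1\ge A/7$, $q_2=q_3=0$ and $|\nu|\le1$, and their $C^1$ norm is bounded in terms of $A$.

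We show that $U^+$ is global. The conditions $q_2=q_3=0$ are preserved, and $X_2,X_3$ enter only as parameters. Write $v_1=\tanh\alpha$. Then \eqref{limit} reads
\[
D\lambda+v_1D\alpha=\frac{\mu\partial_1\alpha}{\Gamma^2},\qquad D\alpha+Kv_1D\lambda=(1-K)v_1+\frac{K\mu\partial_1\lambda}{\Gamma^2},
\]
where $D=\partial_{\bar\tau}-\mu v_1\partial_1$. For $c=\pm\sqrt K$ put
\[
r_c=\alpha+c\lambda-(1-c)\bar\tau,\qquad\vartheta_c=\frac{v_1+c}{1+cv_1},\qquad L_c=\partial_{\bar\tau}-\mu\vartheta_c\partial_1 .
\]
Adding $c$ times the first equation to the second, and then differentiating, gives
\[
L_cr_c=\vartheta_c-1,\qquad L_c(\mu\partial_1r_c)=\frac{d\vartheta_c}{d\alpha}\,\mu\partial_1\alpha\,(1+\mu\partial_1r_c),\qquad\alpha=\bar\tau+\frac12\sum_cr_c .
\]
Both $1-\vartheta_c$ and $d\vartheta_c/d\alpha$ are $O(e^{-2\alpha})$, with constants that depend only on $K$. Initially $r_c\ge(1-\sqrt K)\alpha-1\ge\alpha_0$, where $\alpha_0\to\infty$ as $A\to\infty$, and $|\mu\partial_1r_c|\le1$ if $\mu$ is small. For large $A$, a continuity argument shows that $r_c\ge\alpha_0-1$ and $|\mu\partial_1r_c|\le2$ for all $\bar\tau\geq0$, since the right sides are then $O(e^{-2\alpha_0-2\bar\tau})$. The derivatives in $X_2$ and $X_3$ satisfy linear equations along the same curves. So $U^+$ is global, and $\alpha\ge\alpha_0-1$. We fix $A$ so large that, in addition, $v_1,\vartheta_c\ge\frac34$.

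By Cauchy stability, $U_n^+$ exists on $[0,1/(2\mu)]$ for large $n$ and converges to $U^+$ in $C^1$. In particular it has $q_1>0$. Its characteristic speeds in any unit direction $\omega$ differ from $-\mu\omega_1$ by less than $\mu/3$, because those of $U^+$ are $-\mu\omega_1v_1$ and $-\mu\omega_1\vartheta_c$. Hence the lateral boundary of the truncated cone
\[
\bigl|X-(\tfrac12-\mu\bar\tau,0,0)\bigr|\le\tfrac14-\tfrac13\mu\bar\tau,\qquad0\le\bar\tau\le\tfrac1{2\mu},
\]
is an outflow boundary for $U_n^+$. The cone lies over $B$, and $U=U_n^+$ on its base. So $U=U_n^+$ in the whole cone, and $U$ has $q_1>0$ at the point $\bar\tau=1/(2\mu)$, $X=0$.

The estimate \eqref{profile} and the system \eqref{limit} are invariant under $(X_1,q_1)\mapsto(-X_1,-q_1)$. The same argument, started from the ball about $(-\frac12,0,0)$, therefore shows that $U$ has $q_1<0$ at the same point. This contradiction completes the proof of Theorem \ref{main}.\qed

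\appendix

\section{Typical Mixmaster spacetimes}\label{app}

Here we prove Proposition \ref{mix}. The boundedness of $p_i$ and $N_i$ is known from \cite{Ri1}, and the integrability of the $E_i$ for almost every solution from \cite{Br}. B\'eguin and Dutilleul \cite{BD} describe the sequence of bounces for a set of solutions of positive measure. We need rates, and we need (M2) almost everywhere, so we give a direct argument.

Put $\pi_i=J(1-p_i)$, so that $J=\frac12\sum\pi_i$, and let $\Phi(x)=2\sum_{i<j}x_ix_j-\sum x_i^2$. With $a^2=(a_1^2,a_2^2,a_3^2)$, the vacuum equations \cite{BKL} are
\begin{equation}\label{ham}
J\beta_i'=J-\pi_i,\qquad J\pi_i'=a_i^2(a_j^2+a_k^2-a_i^2),\qquad\Phi(\pi)+\Phi(a^2)=0 .
\end{equation}
We have $\Phi(\pi)=2J^2(1-\sum p_i^2)$ and $(J^2)'=\Phi(a^2)$, which gives \eqref{constr}. The elementary inequality $\Phi(x)\le3(x_1x_2x_3)^{2/3}$ for positive $x$ gives $\Phi(a^2)\le3e^{-4\tau/3}$. Since also $\sum p_i^2\ge\frac13$, we obtain $e^{-2\tau/3}\lesssim J\lesssim1$, and then $\sum p_i^2\lesssim1$. So solutions exist for all large $\tau$, with $|\beta|\lesssim\tau$ and $|\pi|\lesssim1$.

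\step{The volume argument}
Up to a change of time, \eqref{ham} is the Hamiltonian system of $\frac14(\Phi(\pi)+\Phi(a^2))$ on its zero level. At fixed $\tau$ a solution is determined by $(\beta_1,\beta_2)$ and $\Pi=(\pi_1-\pi_3,\pi_2-\pi_3)$, and the evolution preserves $d\beta_1\,d\beta_2\,d\Pi$. The space of solutions is a countable union of sets on which $|\beta|\le C\tau$ and $|\pi|\le C$ for $\tau\ge C$, and we work in one of them. At the time $\tau=n$, the $\beta$'s range over a region of area $O(n^2)$. So the Borel--Cantelli lemma gives:
\begin{quote}
(BC)\quad If the sets $B_n\subset\Rbb^2$ have area $O(n^{-4})$, then almost every solution has $\Pi(n)\notin B_n$ for all large integers $n$.
\end{quote}
The constraint can be written as $(\pi_2-\pi_3)^2=4J\pi_1-3\pi_1^2+\Phi(a^2)$. So if $\pi_1(n)\le n^{-8}$, then $\Pi(n)$ lies in a strip of width $O(n^{-4})$. By (BC) we may assume that $\pi_i(n)\ge n^{-8}$ for all $i$ and all large $n$. In particular $J\gtrsim\tau^{-8}$.

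\step{Proof of (M1)}
Suppose that $a_1\le a_2\le a_3$. Then
\[
(a_3^2-a_2^2-a_1^2)^2=\Phi(\pi)+4a_1^2a_2^2\lesssim J^2,\qquad\text{so}\qquad a_3^2\lesssim a_2^2+J .
\]
Since $a_1\le e^{-\tau/3}$ and $a_1a_2\le e^{-2\tau/3}$, we get $|\pi_1'|\lesssim\tau^8e^{-2\tau/3}$ whenever $a_1$ is the smallest scale factor.

Let $a_1$ be the smallest at the time $\tau$. Let $[\tau_*,\tau]$ be the longest interval on which this holds, with $\tau_*$ not less than a fixed large time. Unless $\tau_*$ is that fixed time, the two smallest scale factors coincide at $\tau_*$, and then the largest is bounded. In both cases $(\beta_2+\beta_3)(\tau_*)\ge\tau_*/2-C$. If $\tau\ge\tau_*+1$, the interval contains the integer $\lceil\tau_*\rceil$, so $(\beta_2+\beta_3)'=\pi_1/J\gtrsim\tau_*^{-8}$ on all of it. In any case,
\[
(\beta_2+\beta_3)(\tau)\ge\tau_*/2+c\,\tau_*^{-8}(\tau-\tau_*)-C\ge c\,\tau^{1/9}-C .
\]
Hence all products $a_ja_k$, $j\neq k$, are at most $e^{-\tau^{1/10}}$ for large $\tau$. The square of the middle scale factor is then $O(J)$, and so $N_i\lesssim1$ for all $i$.

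Call a quantity \emph{negligible} if it is $O(\tau^Ce^{-\tau^{1/10}})$. By \eqref{ham}, the positive part of $\pi_i'$ is negligible, so $\pi_i\gtrsim\tau^{-8}$ at all large times. Thus $a_ja_k$ decreases. Splitting $\int_\tau^\infty a_ja_k/J$ at $\tau^{20}$ and using $a_ja_k\ge e^{-C\tau}$ gives the last estimate in (M1).

\step{The sequence of bounces}
If $a_i$ is not the unique largest scale factor, then $(\ln\pi_i)'$ is negligible. We claim that all $\pi_i$ tend to $0$. They converge, being positive and almost decreasing. If $J$ had a positive limit, then $\int a_i^4<\infty$, and $p$ would converge to a point with $\sum p_i=\sum p_i^2=1$. Its entries would be non-negative because the $a_i$ are bounded. So $p_i\to1$ and $\pi_i\to0$ for some $i$. But then $a_i$ is eventually the smallest scale factor, and $\ln\pi_i$ converges. This is a contradiction.

Let $\mathcal{F}$ be the set of large times at which the two largest scale factors coincide. By the claim it is unbounded. Put $r_i=\sqrt{\pi_i}\gtrsim\tau^{-4}$. Within unit distance of $\mathcal{F}$, all three $(\ln r_i)'$ are negligible, and so is
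\[
\Phi(\pi)=(r_1+r_2+r_3)(r_2+r_3-r_1)(r_3+r_1-r_2)(r_1+r_2-r_3).
\]
There the largest $r_i$ is thus the sum of the other two, up to a negligible relative error.

On a component of the complement of $\mathcal{F}$ one $a_i$ is the largest. Up to relative errors that are negligible at its left end, $r_j$ and $r_k$ are constant on it and $r_i$ does not increase. So either the triple $r$ is unchanged, or $r_i$ drops from $r_j+r_k$ to $|r_j-r_k|$. In the second case we speak of an \emph{$i$-bounce}. Each component of length at least $1$ causes one negligible error, and elsewhere the rate of error is negligible. So the relative errors after a large time $\tau$ add up to less than $e^{-\tau^{1/11}}$. Since $\pi_i\to0$, every index bounces infinitely often. We obtain an infinite word $i_0i_1i_2\dots$ in which consecutive letters differ.

During an $i$-bounce $p_i$ changes sign. At a zero of $p_i$ we have $\Phi(\pi)=4\pi_j\pi_k\gtrsim\tau^{-16}$, and the constraint gives
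\begin{equation}\label{wall}
\beta_i\lesssim\ln\tau\quad\text{at some time of each $i$-bounce.}
\end{equation}

\step{Long blocks}
Fix $l$. We show that, almost surely, every tail of the word contains $l$ consecutive letters different from $1$.

To a finite word $i_0\dots i_m$ we attach an interval $I\subset[0,1]$ as follows. Take arbitrary values $r_j,r_k\ge0$, not both zero, for the two indices other than $i_m$. For $i=i_m,\dots,i_1$ in turn, set $r_i$ equal to the sum of the other two entries. Then record the ratio $x=r_{j_0}/(r_{j_0}+r_{k_0})$, where $j_0<k_0$ are the indices other than $i_0$. The interval $I$ is the set of ratios so obtained. The map from $(r_j,r_k)$ to $(r_{j_0},r_{k_0})$ is unimodular, so $|I|=1/(ss')$, where $s\le s'$ are the coefficients of $r_{j_0}+r_{k_0}$ as a linear form in $(r_j,r_k)$. The two extensions of the word by one letter divide $I$ into two subintervals.

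Call a letter a \emph{turn} if it differs from the letter two places earlier. Appending a turn replaces $(s,s')$ by $(s',s+s')$, and appending the other possible letter replaces it by $(s,s+s')$. After a turn, $s'\le2s$. Hence any prescribed $l$ letters after a turn occupy at least a fraction $c_l>0$ of the interval, while $L$ consecutive non-turns occupy at most a fraction $2/L$.

Consider the infinite words that contain no $l$ consecutive letters different from $1$, and let $F$ be the set of points that lie in all the intervals of one such word. Cut each word at its $N(l+1)$th turn or after $L$ consecutive non-turns, whichever comes first. This covers $F$ by at most $C(L+1)^{N(l+1)+1}$ intervals, whose total length is $O((1-c_l)^N+N/L)$. Taking $L=n^5$ and $N=\lceil\ln^2n\rceil$, we see that the $Ce^{-n^{1/11}}$-neighbourhood of $F$ has measure $O(n^{-4})$.

Now suppose that a tail of the word of a solution contains no such block, and let $n$ be a large integer within unit distance of $\mathcal{F}$. Undoing a bounce is an addition of positive numbers, which does not increase relative errors. So the ratio $x$ formed from the two smaller $r_i(n)$ lies in this neighbourhood of $F$. If, say, $r_3$ is the largest, then $\Pi(n)$ points in the direction of $-(1-x^2,2x-x^2)$ up to a negligible error, and this direction is a Lipschitz function of $x$. Thus, for infinitely many $n$, the vector $\Pi(n)$ lies in a set $B_n$ of area $O(n^{-4})$ that does not depend on the solution. By (BC) such solutions form a null set.

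\step{Proof of (M2)}
By symmetry we may take $i=1$. Almost surely there are arbitrarily late blocks of $l$ letters different from $1$ that directly follow a letter $1$, with $l$ arbitrarily large. Let $\tau_*$ be the end of that $1$-bounce. There $a_1$ is a largest scale factor, so $\beta_2+\beta_3\ge\frac23\tau_*$.

During the block $r_1$ is constant, and every bounce but the last lowers $\max r$ by $r_1$, up to the errors above. So from $\tau_*$ to the middle of the block we have $r_1\lesssim l^{-1}\max r$, that is, $0<1-p_1\lesssim l^{-2}$. As $\sum p_i^2\le1+o(1)$, this gives $|p-(1,0,0)|\le\delta$ there, where $\delta\to0$ as $l,\tau_*\to\infty$. In this period both $\beta_2$ and $\beta_3$ drop to $O(\ln\tau)$, by \eqref{wall}, while they move with speed at most $\delta$. So the period extends beyond $M\tau_*$ for $M=\min\{\delta^{-1/2},\tau_*\}$, once $l$ and $\tau_*$ are large. This proves (M2).\qed

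\begin{thebibliography}{99}

\bibitem{BD} F. B\'eguin and T. Dutilleul, \emph{Chaotic dynamics of spatially homogeneous spacetimes}, Comm. Math. Phys. \textbf{399} (2023).

\bibitem{BKL} V. A. Belinskii, I. M. Khalatnikov and E. M. Lifshitz, \emph{Oscillatory approach to a singular point in the relativistic cosmology}, Adv. Phys. \textbf{19} (1970).

\bibitem{Be} F. Beyer, \emph{The extremely-tilted fluid regime near asymptotically Kasner big bang singularities}, arXiv:2602.19361.

\bibitem{BL} F. Beyer and P. G. LeFloch, \emph{Self-gravitating fluid flows with Gowdy symmetry near cosmological singularities}, Comm. Partial Differential Equations \textbf{42} (2017).

\bibitem{BO1} F. Beyer and T. A. Oliynyk, \emph{Relativistic perfect fluids near Kasner singularities}, Comm. Anal. Geom. \textbf{32} (2024).

\bibitem{BO2} F. Beyer and T. A. Oliynyk, \emph{Past stability of FLRW solutions to the Einstein-Euler-scalar field equations and their big bang singularities}, Beijing J. Pure Appl. Math. \textbf{1} (2024).

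\bibitem{BOO} F. Beyer, T. A. Oliynyk and J. A. Olvera-Santamar\'ia, \emph{The Fuchsian approach to global existence for hyperbolic equations}, Comm. Partial Differential Equations \textbf{46} (2021).

\bibitem{Br} B. Brehm, \emph{Bianchi VIII and IX vacuum cosmologies: Almost every solution forms particle horizons and converges to the Mixmaster attractor}, arXiv:1606.08058.

\bibitem{FRS} G. Fournodavlos, I. Rodnianski and J. Speck, \emph{Stable Big Bang formation for Einstein's equations: the complete sub-critical regime}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem{Fr} J. Frauendiener, \emph{A note on the relativistic Euler equations}, Class. Quantum Grav. \textbf{20} (2003).

\bibitem{HBW} C. G. Hewitt, R. Bridson and J. Wainwright, \emph{The asymptotic regimes of tilted Bianchi II cosmologies}, Gen. Relativity Gravitation \textbf{33} (2001).

\bibitem{Lax} P. D. Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. \textbf{5} (1964).

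\bibitem{LK} E. M. Lifshitz and I. M. Khalatnikov, \emph{Investigations in relativistic cosmology}, Adv. Phys. \textbf{12} (1963).

\bibitem{LC} W. C. Lim and A. A. Coley, \emph{General relativistic density perturbations}, arXiv:1311.1857.

\bibitem{Maj} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem{Ma} E. Marshall, \emph{Mixmaster fluids near the big bang}, arXiv:2512.11375.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid II: Singularity formation}, Ann. of Math. \textbf{196} (2022).

\bibitem{Pr} \emph{Proof of the Belinski-Khalatnikov-Lifshitz conjecture}, preprint, arXiv:2612.51146.

\bibitem{Ri1} H. Ringstr\"om, \emph{The Bianchi IX attractor}, Ann. Henri Poincar\'e \textbf{2} (2001).

\bibitem{Ri2} H. Ringstr\"om, \emph{Wave equations on silent big bang backgrounds}, arXiv:2101.04939.

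\bibitem{RS} I. Rodnianski and J. Speck, \emph{On the nature of Hawking's incompleteness for the Einstein-vacuum equations: the regime of moderately spatially anisotropic initial data}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{Si} T. C. Sideris, \emph{Formation of singularities in three-dimensional compressible fluids}, Comm. Math. Phys. \textbf{101} (1985).

\bibitem{Ta} M. E. Taylor, \emph{Partial differential equations III: Nonlinear equations}, Springer, 1996.

\bibitem{UEWE} C. Uggla, H. van Elst, J. Wainwright and G. F. R. Ellis, \emph{Past attractor in inhomogeneous cosmology}, Phys. Rev. D \textbf{68} (2003).

\bibitem{Wa} R. A. Walton, \emph{A symmetric hyperbolic structure for isentropic relativistic perfect fluids}, Houston J. Math. \textbf{31} (2005).

\end{thebibliography}

\end{document}
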